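# Quasi-periodically forced anharmonic oscillators: reducibility in every dimension and for every growth exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the time dependence from the Schrödinger equation with Hamiltonian $-\Delta+Q(x)+\epsilon V(x,\omega t)$ on $\mathbb R^m$, for small $\epsilon$ and for $\omega$ in a set of asymptotically full measure. Here $Q\sim|x|^\alpha$, $Q$ is radial at infinity if $m\ge2$, and $V$ decays in $x$. The dimension, the number of frequencies and the exponent $\alpha>0$ are arbitrary. It follows that the Floquet spectrum is pure point and that all Sobolev norms stay bounded. For radial polynomials $Q$ of degree at least four we also allow the unbounded forcing $f(\omega t)\cdot x$, which covers the quantum Duffing oscillator in any dimension. The proof uses no gap condition. It is a multiscale induction, started at each high energy from a bound on the length of chains of resonances.

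## 1. Introduction and statement of the results

We study in $\mathcal H=L^2(\mathbb R^m)$, $m\ge1$, the equation
$$
i\dot\psi=(A+\epsilon P(\omega t))\psi,\qquad A=-\Delta+Q(x),\qquad \omega\in\Pi:=[0,1]^n. \tag{1.1}
$$
The hypotheses are as follows.

**A1.** $Q\ge1$ is smooth, and there are $\alpha>0$ and $0<\delta\le\alpha$ such that
$$
|\partial^\mu(Q-|x|^\alpha)|\le C_\mu|x|^{\alpha-\delta-|\mu|},\qquad |x|\ge1 .
$$
If $m\geq2$, $Q$ is radial outside a compact set. We write $\mathcal H^s=D(A^s)$.

**A2.** $P(\phi)$ is bounded and self-adjoint, and $P\in C^\infty(\mathbb T^n;\mathcal L(\mathcal H^s))$ for every $s\ge0$.

**A3.** $P=w\tilde Pw$ with $w=\langle x\rangle^{-\beta/2}$. If $T_g$ denotes the action of a rotation, the map $(g,\phi)\mapsto T_g\tilde P(\phi)T_g^{-1}$ is smooth from $SO(m)\times\mathbb T^n$ to $\mathcal L(\mathcal H)$. The exponent satisfies $\beta>\beta_*$, where

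- $\beta_*=0$ if $\alpha\ge2$;
- $\beta_*=1$ if $\alpha<2$ and $m=1$;
- $\beta_*=\beta_*(\alpha,\delta,m,n)$ is a finite constant, fixed in Section 3, if $\alpha<2$ and $m\geq2$.

We allow $P$ to depend on $\epsilon$ and $\omega$. In that case the above bounds must be uniform, and $P$ must be uniformly Lipschitz in $\omega$ in the norm of $\mathcal L(\mathcal H)$.

**Theorem 1.1.** *There are sets $\Pi^\epsilon\subset\Pi$, with $|\Pi\setminus\Pi^\epsilon|\to0$ as $\epsilon\to0$, such that for $\omega\in\Pi^\epsilon$ there exist real numbers $E_j\to+\infty$ and functions $\psi^j\in C^\infty(\mathbb T^n;\mathcal S(\mathbb R^m))$ satisfying:*

**T1.** *For each $\phi$, the map $U(\phi):c\mapsto\sum_jc_j\psi^j(\phi)$ is unitary from $\ell^2$ onto $\mathcal H$.*

**T2.** *The substitution $\psi=U(\omega t)c$ turns (1.1) into $i\dot c_j=E_jc_j$.*

**T3.** *For every $s\ge0$, uniformly in $\phi$,*
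$$
\|A^sU(\phi)c\|^2\asymp\sum_j\langle E_j\rangle^{2s}|c_j|^2 .
$$

**Corollary 1.2.** *Let $\omega\in\Pi^\epsilon$ and $s\ge0$. Each solution with $\psi(0)\in\mathcal H^s$ is almost periodic in $\mathcal H^s$, and $\|A^s\psi(t)\|\le C_s\|A^s\psi(0)\|$ for all $t\in\mathbb R$.*

**Corollary 1.3.** *For $\omega\in\Pi^\epsilon$, the Floquet Hamiltonian*
$$
K=-i\omega\cdot\partial_\phi+A+\epsilon P(\phi)
$$
*on $L^2(\mathbb T^n;\mathcal H)$ has pure point spectrum, with eigenvalues $E_j+\omega\cdot k$, $k\in\mathbb Z^n$.*

**Remark 1.4.**

1. For $m=1$ and $\alpha>2$ the gaps of $A$ grow. Bambusi and Graffi [BG] proved reducibility in that case, for unbounded perturbations, and their result was extended in [LY, Ba]. They left open the nature of the Floquet spectrum for $0<\alpha\le2$. The harmonic case has since been treated in [W, GT, HW] and, for $m\geq2$, in [GP, LW, BGMR].

2. For $\alpha<2$ the gaps shrink to zero. Power bounds on the energy of certain systems with shrinking gaps are proved in [DLS]. Reducibility with shrinking gaps is known for equations on tori whose perturbation is, or can be made, smoothing of high order [BBHM, M]. For $m\ge2$, reducibility is known on $\mathbb T^m$ [EK] and on Zoll manifolds [FGN], where the spectrum splits into separated clusters. For planar anharmonic oscillators, the closest result is the $\langle t\rangle^{0+}$ bound on Sobolev norms of [BL], which holds for large unbounded perturbations. To our knowledge, Theorem 1.1 is new whenever $\alpha<2$, and whenever $\alpha>2$ and $m\ge2$.

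3. The induction of Section 4 is modelled on [FS, DK]. The use of such inductions for Floquet Hamiltonians, with double resonances removed by moving $\omega$, comes from [BW, W]. Separating singular sites into short chains is an idea of Bourgain [Bo], and our use of divided differences follows [HS]. The main new steps are the bound on chains (Lemma 3.2) and its use to start the induction at energy $E$ from a scale $E^a$, $a<1$.

For potentials, the result takes the following form.

**Theorem 1.5.** *Let $Q$ satisfy A1. Let $V$ be real and smooth, with*
$$
|\partial_\phi^{\mu'}\partial_x^\mu V(x,\phi)|\le C_{\mu\mu'}\langle x\rangle^{-\beta-|\mu|},\qquad\beta>\beta_* .
$$
*Then Theorem 1.1 and its corollaries hold for the following Hamiltonians:*

*(i) $-\Delta+Q(x)+\epsilon V(x,\omega t)$;*

*(ii) $-\Delta+Q(x)+\epsilon f(\omega t)\cdot x+\epsilon V(x,\omega t)$, where $f\in C^\infty(\mathbb T^n;\mathbb R^m)$, provided that $Q$ is a polynomial in $|x|^2$ and $\alpha\ge4$.*

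**Remark 1.6.**

1. Part (i) applies to every $V$ that is Schwartz in $x$, whatever $m$, $n$ and $\alpha$ may be. Part (ii) includes the Duffing oscillator $-\Delta+|x|^4+\epsilon f(\omega t)\cdot x$. Its one-dimensional version was singled out in [BG] and settled in [LY].

2. Inside a ball $Q$ is arbitrary, so the unperturbed classical motion need not be integrable. Radial symmetry at infinity is essential to our proof when $m\ge2$.

3. We do not claim that $U$ is close to the identity, and we say nothing about frequencies outside $\Pi^\epsilon$.

## 2. The formal scheme

Set
$$
\gamma=\frac12+\frac1\alpha,\qquad D=m\gamma,\qquad \tau=4n+4D+2,\qquad M=2\tau+n+1 .
$$
The operator $A$ has $O(\lambda^D)$ eigenvalues below $\lambda$. We always take $|\epsilon|\le1$, and we use the sup norm on integer vectors.

After a Fourier expansion in $\phi$, $K$ acts on $\ell^2(\mathbb Z^n;\mathcal H)$ by
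$$
(K\psi)_k=(\omega\cdot k+A)\psi_k+\epsilon\sum_{k'}\hat P_{k-k'}\psi_{k'} . \tag{2.1}
$$
Let $K_L$ be its compression to the box $|k|\le L$. The compression to the same box centred at $x\in\mathbb Z^n$ is equivalent to $K_L+\omega\cdot x$.

We call $E\in\mathbb R$ *$L$-resonant* if $\operatorname{dist}(E,\operatorname{Spec}K_L)<L^{-\tau}$. The property to be carried from one scale to the next is

$\mathbf G(L,E)$: *either $E$ is $L$-resonant, or* $\ \|1_{|k|\ge L/2}(K_L-E)^{-1}1_{k=0}\|\le L^{-n-1}$.

We shall always verify it by cutting a solution where it is small.

**Lemma 2.1.** *Suppose $E$ is not $L$-resonant. Let $\chi$ be an orthogonal projection that preserves the domain of $K_L$, with $\chi1_{k=0}=0$ and $\chi\ge1_{|k|\ge L/2}$. Assume that*
$$
\|[K_L,\chi]\psi\|\le L^{-M}\|\psi\|
$$
*whenever $(K_L-E)\psi$ is supported at $k=0$. Then $\mathbf G(L,E)$ holds.*

**Proof.** Let $(K_L-E)\psi$ be a unit vector supported at $k=0$. Then $\|\psi\|\le L^\tau$ and $(K_L-E)\chi\psi=[K_L,\chi]\psi$. Hence $\|\chi\psi\|\le L^{2\tau-M}$. ∎

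In the other direction, $\mathbf G$ gives a contraction.

**Lemma 2.2.** *Let $\ell$ be large. Suppose that $E-\omega\cdot x$ is not $\ell$-resonant and that $\mathbf G(\ell,E-\omega\cdot x)$ holds. If $\psi$ is polynomially bounded and $(K-E)\psi=0$ on the box $|k-x|\le\ell$, then for every $N$*
$$
\|\psi_x\|\le\frac12\max_{|k|\le2\ell}\|\psi_{x+k}\|+C_N\sum_{|k|>\ell}|k|^{-N}\|\psi_{x+k}\| . \tag{2.2}
$$

**Proof.** With $G=(K_\ell+\omega\cdot x-E)^{-1}$ we have
$$
\psi_x=-\epsilon\sum_{|k|\le\ell<|k'|}G_{0k}\hat P_{k-k'}\psi_{x+k'} .
$$
The terms with $|k|\ge\ell/2$ and $|k'|\le2\ell$ have total weight $O(1/\ell)$. In the other terms $|k-k'|\ge|k'|/2$, and we use $\|G\|\le\ell^\tau$ together with the rapid decay of $\hat P$. ∎

Nonresonance conditions will be imposed on the eigenvalues of $K_\ell$ only up to energy about $\ell^2$, where their number is polynomial in $\ell$. No information on gaps is then needed. The price is that a high energy $E$ enters the induction only at a scale $E^a$, where the smallness of $\epsilon$ no longer helps. Section 3 supplies these starting estimates, and Section 4 carries out the induction.

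## 3. Isolating the resonances at high energy

Multiplying $Q$ by a radial cutoff, we obtain a smooth $Q_0\ge0$ that vanishes for $|x|\le1$, equals $Q$ outside a ball, and is radial if $m\ge2$. Put $H=-\Delta+Q_0$.

For $m\ge2$, let $\pi_l$ be the projection onto angular momentum $l\geq0$, and let $H_l$ be the corresponding part of $H$. Set $\nu=l+m/2-1$ and
$$
I(\lambda,\nu)=\frac1\pi\int_0^\infty\Big(\lambda-Q_0(r)-\frac{\nu^2}{r^2}\Big)_+^{1/2}dr .
$$
For $m=1$ we use the single value $l=\nu=0$, with $\pi_0=1$, and integrate over $\mathbb R$. Finally, put $F(\lambda)=4I(\lambda,0)$. By Lemma 5.1, there is $c_0>0$ such that
$$
F^{(j)}(\lambda)=(c_0\lambda^\gamma)^{(j)}+O(\lambda^{\gamma-j-\delta/\alpha}),\qquad j\ge0. \tag{3.1}
$$

By a *form* we mean a nonzero homogeneous polynomial in $n$ variables, with integer coefficients and with degree between $1$ and $\lceil\gamma\rceil$. Its *height* is the largest modulus of a coefficient. We write $\|\cdot\|_{\mathbb T}$ for the distance to $\mathbb Z$.

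Let $\mathcal D_\Gamma$ be the set of $\omega\in\Pi$ such that
$$
\Big|\sum_{i=1}^sb_ip_i(\omega)\Big|\ge\Gamma^{-1}(\mathsf h\log 3|b|)^{-C_1}|b|^{1-s}, \tag{3.2}
$$
$$
\|p_1(\omega)\|_{\mathbb T}\ge\Gamma^{-1}\mathsf h^{-C_1},\qquad \|c_0p_1(\omega)\|_{\mathbb T}\ge\Gamma^{-1}\mathsf h^{-C_1}. \tag{3.3}
$$
These inequalities are required for $s\le3$, all $b\in\mathbb Z^s\setminus\{0\}$, and all linearly independent forms $p_1,\dots,p_s$ of height at most $\mathsf h$. By Lemma 5.4, $C_1$ can be chosen so that $|\Pi\setminus\mathcal D_\Gamma|\to0$ as $\Gamma\to\infty$.

**Proposition 3.1.** *There are $1/2<a<a'<1$ with the following property. For each $\Gamma$ there is $R_0$ such that $\mathbf G(L,R)$ holds whenever $\omega\in\mathcal D_\Gamma$, $R\ge R_0$ and $R^a\le L\le R^{a'}$.*

Put $\rho=\lceil R^\varsigma\rceil$. The notation $X\preceq Y$ means $X\le C\rho^{C'}Y$, where $C'$ depends only on $\alpha$ and $n$, and $C$ is independent of $R$, $L$, $\epsilon$ and $\omega\in\mathcal D_\Gamma$. The number $\varsigma>0$ is taken small after all the exponents $C'$ have been fixed, and then $R$ is taken large. For $\alpha<2$ the choice of $\varsigma$ does not involve $\beta$.

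For $\alpha\ge2$ we may assume $\beta<1$. Define
$$
d=\rho R^{-\beta/\alpha}\quad(\alpha\ge2),\qquad\qquad d=\rho R^{-1/\alpha}\quad(\alpha<2).
$$
A *site* is a pair $(k,l)$ with $|k|\le L$. Its *energy* is $R-\omega\cdot k\in[R/2,2R]$. The site is *singular* if
$$
\operatorname{dist}(R-\omega\cdot k,\operatorname{Spec}H_l)\le d
$$
and, in the case $\alpha<2$, also $l\le\rho\sqrt R$. A *chain* is a finite sequence of distinct singular sites $(k_i,l_i)$ in which consecutive sites are at distance at most $4\rho^2$.

**Lemma 3.2.** *There is $a_0<1$ such that every chain satisfies $|k_i-k_0|\le R^{a_0}$ for all $i$.*

**Proof of Proposition 3.1, given Lemma 3.2.** Choose $\max(a_0,1/2)<a<a'<1$. Write
$$
K_L=K^0+w\tilde Vw,\qquad K^0=\omega\cdot k+H,
$$
where $w\tilde Vw$ is the compression of $Q-Q_0+\epsilon P$. By Lemma 5.3, the blocks of $\tilde V$ decay faster than any power of the distance between sites.

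Let $(K_L-R)\psi$ be supported at $k=0$. For a set $X$ of sites, let $\pi_X$ be the associated projection, which commutes with $w$ and $K^0$. Put $u(X)=\|w\pi_X\psi\|$.

Let $Z$ consist of the singular sites and the sites with $k=0$, and let $\Theta=1_{|K^0-R|\le d}$. If $X\cap Z=\emptyset$, then
$$
w\pi_X\psi=-\big[w(K^0-R)^{-1}(1-\Theta)w\big]\pi_X\tilde Vw\psi+w\Theta\pi_X\psi .
$$
By Lemma 5.2(a), the norm of the bracket tends to $0$ as $R\to\infty$.

The last term vanishes unless $\alpha<2$ and $m\ge2$. In that case it involves only $l>\rho\sqrt R$, and Lemma 5.2(b) bounds it by $CR^{D/2}\rho^{-\lfloor\beta/2\rfloor}\|\psi\|$. We fix $\beta_*>1$ so that this is $O(R^{-M-1})\|\psi\|$.

Thus, if $X'$ is the $\rho$-neighbourhood of $X$,
$$
u(X)\le\tfrac12u(X')+CR^{-M-1}\|\psi\| . \tag{3.4}
$$

Join two points of $Z$ if their distance is at most $4\rho^2$. Let $Z_0$ be the component containing the sites with $k=0$, and let $B$ be its $2\rho^2$-neighbourhood. By Lemma 3.2, $B\subset\{|k|<L/2\}$.

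Let $X$ be the set of sites within distance $\rho$ of both $B$ and its complement. Its distance from $Z$ exceeds $\rho^2$. We may therefore iterate (3.4) $\rho$ times, which gives $u(X)\le CR^{-M-1}\|\psi\|$. Moreover $\|[\tilde V,\pi_B](1-\pi_X)\|=O(\rho^{-\infty})$. Hence
$$
\|[K_L,\pi_B]\psi\|=\|w[\tilde V,\pi_B]w\psi\|\le CR^{-M-1}\|\psi\|\le L^{-M}\|\psi\| .
$$
Lemma 2.1 now applies with $\chi=1-\pi_B$. ∎

**Proof of Lemma 3.2 for $\alpha\ge2$.** At each site of the chain, choose an eigenvalue of $H_l$ within $d$ of the energy. By Lemma 5.1(a), the corresponding value of $I$ is $j+\frac12+O(R^{-1/2})$ with $j\in\mathbb Z$.

Let $(q,\Delta l,\Delta j)$ be the increment of $(k,l,j)$ from a site to one of its neighbours in the chain. We expand $I$ at the first site, using Lemma 5.1(b). Since $R^{-\gamma}\le R^{-1/2}=R^{\gamma-1-1/\alpha}$, we obtain
$$
|\Delta j+I_\lambda\,\omega\cdot q-I_\nu\,\Delta l|\preceq R^{\gamma-1-\beta/\alpha},\qquad I_\lambda\asymp R^{\gamma-1}. \tag{3.5}
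$$

If $\alpha=2$, then (3.5) and Lemma 5.1(b) give $\|\omega\cdot q\|_{\mathbb T}\preceq R^{-\beta/2}+R^{-\delta/8}$. So $q=0$ by (3.3).

Let $\alpha>2$, so that $\gamma<1$. If $\Delta l=0$, then (3.5) forces $\Delta j=0$, and (3.2) then forces $q=0$. Hence every step has $\Delta l\ne0$.

Now write (3.5) for both neighbours of a site and eliminate $I_\nu$. With $\tilde q=\Delta l'\,q-\Delta l\,q'$, this gives
$$
\|I_\lambda\,\omega\cdot\tilde q\|_{\mathbb T}\preceq R^{\gamma-1-\beta/\alpha}.
$$
The nearest integer is again $0$, so $\tilde q=0$. Therefore $q/\Delta l$ is constant along the chain, and
$$
|k_i-k_0|\le4\rho^2|l_i-l_0|\preceq R^\gamma .\qquad∎
$$

In the rest of this section $\alpha<2$. Write
$$
\gamma=r+\vartheta,\qquad r=\lfloor\gamma\rfloor\ge1,\qquad \kappa=\min(1/2,\gamma-1).
$$
Since $2\nu\in\mathbb Z$ and $F'd=O(\rho R^{-1/2})$, Lemma 5.1(a,c) shows that the energies $\lambda_i$ of a chain satisfy
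$$
|F(\lambda_i)-N_i|\le C\rho^3R^{-\kappa},\qquad N_i\in\mathbb Z . \tag{3.6}
$$
From now on we retain only the points $k_i$ and condition (3.6), and we delete consecutive repetitions.

For a finite set $Y\subset\mathbb Z^n$, let $h_Y(j)$ be the dimension of the space of restrictions to $Y$ of polynomials of degree at most $j$.

**Lemma 3.3.** *Let $Y$ be a set of points of a chain, with diameter $\preceq1$, and let $\lambda$ be the energy of one of them. Let $1\le j\le\lceil\gamma\rceil$. Then there are $h_Y(j)-h_Y(j-1)$ linearly independent forms $p$ of degree $j$ and height $\preceq1$ such that*
$$
\|F^{(j)}(\lambda)p(\omega)/j!\|_{\mathbb T}\preceq R^{-\kappa}+R^{\gamma-j-1}.
$$

**Proof.** Take the distinguished point as origin. Choose $Y'\subset Y$ so that, on polynomials of degree at most $j$, the evaluations at $Y'$ are a basis of the span of the evaluations at $Y$.

The vectors $(c_k)_{k\in Y'}$ that annihilate all polynomials of degree less than $j$ form a space of dimension $h_Y(j)-h_Y(j-1)$. By Cramer's rule, this space has an integer basis with entries $\preceq1$.

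Put $p_c(\omega)=\sum_kc_k(-\omega\cdot k)^j$. If $p_c$ is the zero polynomial, then $c$ also annihilates the monomials of degree $j$, and so $c=0$. Finally, $\sum_kc_kF(\lambda-\omega\cdot k)$ is within $\preceq R^{-\kappa}$ of an integer by (3.6). Taylor's formula gives the estimate. ∎

**Lemma 3.4.** *Let $\vartheta>0$, $\sigma\asymp R^\vartheta$ and $s\in\{2,3\}$. If $s$ linearly independent forms of height $\preceq1$ satisfy $\|\sigma p_i(\omega)\|_{\mathbb T}\preceq R^{-\kappa}$, then $\vartheta\ge(s-1)\kappa$.*

**Proof.** The integers $n_i$ nearest to $\sigma p_i(\omega)$ are $\preceq R^\vartheta$ in modulus. The pigeonhole principle gives an integer vector $b\neq0$ with $\sum b_in_i=0$ and $|b|\preceq R^{\vartheta/(s-1)}$. By (3.2),
$$
|b|^{1-s}\preceq\Big|\sum b_ip_i(\omega)\Big|\preceq|b|R^{-\kappa-\vartheta}.
$$
Thus $R^{\kappa+\vartheta}\preceq R^{s\vartheta/(s-1)}$. For small $\varsigma$ this implies the claim. ∎

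**Proof of Lemma 3.2 for $\alpha<2$.**

*Case 1: $\vartheta=0$ or $\vartheta>1/2$.* Here $\kappa=1/2$. Take $j=\lceil\gamma\rceil$. We claim that no form can satisfy the conclusion of Lemma 3.3.

For $\vartheta=0$, such a form would have $\|c_0p(\omega)\|_{\mathbb T}\preceq R^{-1/2}+R^{-\delta/\alpha}$ by (3.1). This contradicts (3.3).

For $\vartheta>1/2$, (3.1) and (3.2) show that $|F^{(j)}(\lambda)p(\omega)|$ equals $R^{\vartheta-1}$ up to powers of $\rho$. This is much smaller than $1$ and much larger than $R^{-1/2}$, which again contradicts the conclusion of Lemma 3.3.

Hence $h_Y(j)=h_Y(j-1)$ for every $Y$ as in that lemma. The restrictions of the polynomials of degree less than $j$ are then stable under multiplication by the coordinates. So they include all functions on $Y$, and $|Y|\le\binom{n+j-1}n$.

If the chain had more distinct points than this bound, its first $\binom{n+j-1}n+1$ distinct points would form a set of diameter $\preceq1$ violating it. So the chain has diameter $\preceq1$.

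*Case 2: $r=1$ and $0<\vartheta\le1/2$.* Here $\kappa=\vartheta$. Put $q_i=k_{i+1}-k_i$, $n_i=N_i-N_{i+1}$ and $\sigma_i=F'(\lambda_i)$. Since $F''\asymp R^{\kappa-1}\le R^{-\kappa}$,
$$
|\sigma_i\,\omega\cdot q_i-n_i|\preceq R^{-\kappa},\qquad|\sigma_{i+1}-\sigma_i|\preceq R^{-\kappa}.
$$
So each $\sigma_i$ is within $\preceq R^{-\kappa}$ of the set
$$
\{N/(\omega\cdot q):\ N\in\mathbb Z,\ 0<|q|\le4\rho^2\}.
$$
The same is then true of every point of the interval spanned by the $\sigma_i$. The displayed set has $\preceq1$ points in each unit interval. Consequently, along the whole chain,
$$
|\sigma_i-\sigma_0|\preceq R^{-\kappa},\qquad|\lambda_i-\lambda_0|\preceq R^{1-2\kappa},\qquad|\sigma_0\,\omega\cdot q_i-n_i|\preceq R^{-\kappa}. \tag{3.7}
$$

By Lemma 3.4, the steps $q_i$ span at most a plane. If they span a line, (3.7) and (3.2) give $|k_i-k_0|\preceq R^{1-2\kappa}$.

Otherwise, take two independent steps $q,q'$, and let $N,N'$ be the corresponding integers $n_i$. On their plane define the linear function
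$$
\xi(xq+yq')=\sigma_0\,\omega\cdot(xq+yq')-xN-yN'.
$$
Then $|\xi(q)|,|\xi(q')|\preceq R^{-\kappa}$.

If $q_i=xq+yq'$, the number $n_i-xN-yN'$ is rational with denominator $\preceq1$ and has size $\preceq R^{-\kappa}$. It therefore vanishes. Summing over the steps and using (3.6) and (3.7),
$$
|\xi(k_i-k_0)|=|\sigma_0(\lambda_0-\lambda_i)-(N_0-N_i)|\preceq R^{-\kappa}R^{1-2\kappa}.
$$
In the basis $q,q'$, the linear functions $\omega\cdot k$ and $\xi(k)$ have determinant $N\,\omega\cdot q'-N'\,\omega\cdot q$. Since $0<|N|,|N'|\preceq R^\kappa$, (3.2) shows that its reciprocal is $\preceq R^{\kappa}$. Cramer's rule again yields $|k_i-k_0|\preceq R^{1-2\kappa}$.

*Case 3: $r\ge2$ and $0<\vartheta\le1/2$.* Here $\kappa=1/2$. We use two classical results.

- **Macaulay's theorem** [BH, Thm. 4.2.10]. If the component of degree $r$ of a standard graded algebra has dimension $s\le r$, then all components of higher degree have dimension at most $s$.
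- **The Bombieri–Pila bound** [BP]. A plane algebraic curve of bounded degree has $O(X^{2/3})$ integer points in a square of side $X$, apart from those on lines contained in the curve. The constant depends only on the degree.

Let $X=\rho^{C_*}$, with $C_*>6$ a large constant. Cut the chain into consecutive *pieces* of diameter between $X$ and $2X$, sharing their endpoints, followed by a remainder of diameter less than $X$.

For a piece $Y$, Lemmas 3.3 and 3.4 give $h_Y(r)-h_Y(r-1)\le2$. Apply Macaulay's theorem to the graded algebra associated with the filtration of the functions on $Y$ by degree. It gives $h_Y(j)\le C+2j$ for all $j$. For a fixed large $j$ this is less than $\binom{j+2}2$. So the projection of $Y$ to each coordinate plane lies on a curve of bounded degree.

Some coordinate, say the first, takes at least $X/(4\rho^2)$ values on $Y$. Keep one point for each value. Apply the Bombieri–Pila bound successively in the coordinate planes $(1,2),\dots,(1,n)$, each time keeping a fixed proportion of the points, with collinear projections. We obtain at least $cX/\rho^2$ points of $Y$ on a line $k_*+tq$, $t\in\mathbb Z$, with $q$ primitive and $|q|\le C\rho^2$. We call these points *marked*.

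Put $\varphi(t)=F(R-\omega\cdot(k_*+tq))$. Then
$$
|\varphi^{(r+1)}|\asymp R^{\vartheta-1}|\omega\cdot q|^{r+1}.
$$
Take $r+2$ points of the chain on this line, at mutual distances $\preceq1$. The divided difference of order $r+1$ of their integers $N_i$ is a rational number with denominator $\preceq1$. By (3.6) its size is $\preceq R^{-1/2}$, so it is zero. It follows that on any sequence of such points with gaps $\preceq1$, the $N_i$ are the values of one polynomial in $t$ of degree at most $r$.

Suppose $r+2$ points of such a sequence are mutually $T$-separated in $t$. The divided difference of $\varphi$ at these points is then $O(\rho^3R^{-1/2}T^{-r-1})$. Hence
$$
T^{r+1}\le C\rho^{C'}R^{1/2-\vartheta},\qquad\text{with $C'$ independent of $C_*$.} \tag{3.8}
$$

If $\vartheta=1/2$, the marked points of a single piece allow $T\ge cX/\rho^2$. This contradicts (3.8) when $C_*$ is large. So there are no pieces, and the chain has diameter less than $X$.

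If $\vartheta<1/2$, the lines of two consecutive pieces coincide. Indeed, otherwise the union $Y$ of their marked points would have, for $1\le j\le r$, $h_Y(j)=2j+1$ (coplanar lines) or $h_Y(j)=2j+2$ (skew lines). This gives $h_Y(r)-h_Y(r-1)=2$, which Lemmas 3.3 and 3.4 exclude.

So all marked points lie on one line, with gaps $O(X)$, and the entire chain is within $O(X)$ of them. By (3.8), the diameter of the chain is $\preceq R^{1/6}$. ∎

## 4. Iteration

Fix a large integer $\Gamma$. Let $\Pi_\Gamma^\epsilon$ be the set of $\omega\in\mathcal D_\Gamma$ such that, for every integer $\ell\ge\Gamma$,
$$
|\mu-\mu'+\omega\cdot k|>2\ell^{-\tau}\quad\text{if }\ \mu,\mu'\in\operatorname{Spec}K_\ell,\ \ \mu,\mu'\le\ell^2+1,\ \ 3\ell\le|k|\le\ell^2 . \tag{4.1}
$$

For small $\epsilon$, the ordered eigenvalues of $K_\ell$ are $(\ell+1)$-Lipschitz in each coordinate of $\omega$. At most $C\ell^{n+2D}$ of them can ever be below $\ell^2+1$. In the direction of a largest component of $k$, the function $\mu-\mu'+\omega\cdot k$ is monotone, with slope at least $1$ in modulus. So each inequality in (4.1) excludes a set of measure $O(\ell^{-\tau})$, and
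$$
|\mathcal D_\Gamma\setminus\Pi^\epsilon_\Gamma|\le C\sum_{\ell\ge\Gamma}\ell^{4n+4D-\tau}\le C/\Gamma . \tag{4.2}
$$

**Proposition 4.1.** *There is $\epsilon_*(\Gamma)>0$ such that, for $|\epsilon|<\epsilon_*(\Gamma)$ and $\omega\in\Pi^\epsilon_\Gamma$, the property $\mathbf G(L,E)$ holds for all integers $L\ge\Gamma$ and all $E\le L^{1/a}$.*

**Proof.** We use induction on $L$. Fix $b\in(a/a',1)$, so that $b>1/2$. Let $L_1=L_1(\Gamma)$ be large enough for the estimates below; it does not depend on $\epsilon$.

For $L\le L_1$, apply Lemma 2.1 with $\chi=1_{k\ne0}$. Since $[K_L,\chi]=O(\epsilon)$, this determines $\epsilon_*$.

For $L>L_1$ and $L^{1/a'}\le E\le L^{1/a}$, apply Proposition 3.1.

There remains the case $L>L_1$ and $E<L^{1/a'}$. Put $\ell=\lfloor L^b\rfloor\ge\Gamma$. For $|x|\le L$ we have $E-\omega\cdot x\le\ell^{1/a}$, so $\mathbf G(\ell,E-\omega\cdot x)$ holds by induction.

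Since $2L\le\ell^2$, condition (4.1) shows that the points $x$ for which $E-\omega\cdot x$ is $\ell$-resonant form a set of diameter less than $3\ell$. Thus, for $L_*=L/8$ or for $L_*=3L/8$, the shell $\big||x|-L_*\big|\le L/10$ contains none of them.

Let $(K_L-E)\psi$ be supported at $k=0$, and extend $\psi$ by zero. Iterating (2.2) $\lfloor L/(40\ell)\rfloor$ times gives
$$
\|\psi_x\|=O(L^{-\infty})\|\psi\|\qquad\text{for }\big||x|-L_*\big|\le L/20 .
$$
Hence $\chi=1_{|k|>L_*}$ satisfies $\|[K_L,\chi]\psi\|=O(L^{-\infty})\|\psi\|$, and Lemma 2.1 applies. ∎

**Proof of Theorem 1.1 and Corollary 1.3.** Let $\Gamma(\epsilon)\to\infty$ slowly enough that $|\epsilon|<\epsilon_*(\Gamma(\epsilon))$, and put $\Pi^\epsilon=\Pi^\epsilon_{\Gamma(\epsilon)}$. The measure estimate follows from (4.2) and Lemma 5.4. Fix $\omega\in\Pi^\epsilon$.

*Step 1: decay of solutions.* Let $K\psi=E\psi$, with $\|\psi_k\|\le C_0\langle k\rangle^{N_0}$ and $\|\psi_0\|=1$. Choose $p>1$ with $a_1:=ap^2<1$. Let $\ell$ be large, with $\ell^{1/a}\ge2E$. Proposition 4.1 gives $\mathbf G(\ell,E-\omega\cdot x)$ for all $|x|\le2\ell^{p^2}$.

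For some $|x|\le\ell^p$, the number $E-\omega\cdot x$ must be $\ell$-resonant. Otherwise, iterating (2.2) would give $\|\psi_0\|=O(\ell^{-\infty})$. By (4.1), there is then no resonance for $2\ell^p\le|x|\le2\ell^{p^2}$.

Starting the iteration of (2.2) at a point $k$, with $\ell=\lfloor|k|^{1/p^2}\rfloor$, we find
$$
\|\psi_k\|\le C_N|k|^{-N}\qquad\text{for }|k|\ge C\langle E\rangle^{a_1}. \tag{4.3}
$$
For given $C_0$ and $N_0$, the constants do not depend on $E$ or $\psi$.

*Step 2: point spectrum.* Let $J$ be a bounded interval. Solving (2.1) for $A\psi_k$ and using A2, we see by induction that $\langle k\rangle^{-j}A^j1_J(K)$ is bounded for every $j\in\mathbb N$. Hence $\langle k\rangle^{-j-n}1_J(K)$ is Hilbert–Schmidt for $j>D$.

By the expansion in generalized eigenfunctions [PSW], spectrally almost every $E$ admits a nonzero polynomially bounded solution of $K\psi=E\psi$. After a translation in $k$, Step 1 shows that this solution belongs to $\ell^2$. So $K$ has pure point spectrum.

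*Step 3: the basis.* Multiplication by $e^{ik\cdot\phi}$ shifts eigenvalues by $\omega\cdot k$, and $\omega$ is rationally independent. Choose one eigenvalue in each class modulo $\omega\cdot\mathbb Z^n$, and an orthonormal basis of its eigenspace. Then translate each basis vector so that $\|\psi_k\|$ is maximal at $k=0$.

This gives eigenpairs $(E_j,\psi^j)$ such that the functions $e^{ik\cdot\phi}\psi^j$ form an orthonormal basis of $L^2(\mathbb T^n;\mathcal H)$. Estimate (4.3) holds uniformly in $j$. The equation at $k=0$ shows that the $E_j$ are bounded below.

Equation (2.1) also gives $\|A^s\psi^j_k\|\le C_s(\langle E_j\rangle\langle k\rangle)^s$ for $s\in\mathbb N$. By interpolation, (4.3) holds in every $\mathcal H^s$. In particular, $\psi^j\in C^\infty(\mathbb T^n;\mathcal S)$.

Comparing Fourier coefficients, we get $\langle\psi^i(\phi),\psi^j(\phi)\rangle=\delta_{ij}$. So $U(\phi)$ is an isometry.

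*Step 4: Sobolev bounds.* For dyadic $R$, let $U_R$ be the restriction of $U$ to the indices with $R\le\langle E_j\rangle<2R$. For these indices $\|A\psi^j(\phi)\|\le CR^C$. By orthonormality and the eigenvalue count for $A$, their number is polynomial in $R$. In particular $E_j\to+\infty$.

By (4.3), $U_R$ is a trigonometric polynomial of degree $O(R^{a_1})$, up to an error $O(R^{-\infty})$ in $C^1(\mathbb T^n;\mathcal L(\ell^2,\mathcal H^s))$.

For $s\in\mathbb Z$, put $n_s=\sup_\phi\|A^sU_R(\phi)\|$. The eigenvalue equation reads
$$
AU_R-U_R\operatorname{diag}(E_j)=i\omega\cdot\partial_\phi U_R-\epsilon PU_R .
$$
By Bernstein's inequality and A2, extended to $s<0$ by duality, the right side has norm at most $CR^{a_1}n_s+O(R^{-\infty})$ as a map into $\mathcal H^s$. Since $a_1<1$, for large $R$ we obtain
$$
n_{s+1}\le CRn_s+O(R^{-\infty}),\qquad n_s\le CR^{-1}n_{s+1}+O(R^{-\infty}).
$$
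As $n_0\le1$, it follows that $n_s\le C_sR^s$ for all $s\in\mathbb Z$. For bounded $R$ this is immediate. Therefore
$$
\|1_{R'\le A<2R'}\,U_R(\phi)\|\le C_N\min(R/R',R'/R)^N .
$$
Schur's test shows that $U$ and $U^*$ are uniformly bounded between the corresponding weighted spaces. This is T3.

*Step 5: completeness.* Let $u\in\mathcal H^1$. Parseval's identity for the constant function $u$, together with Bessel's inequality, gives $\|U(\phi)^*u\|=\|u\|$ for almost every $\phi$. By Step 4, $U(\phi)^*u$ is continuous in $\phi$, so the equality holds everywhere. This proves T1.

Finally, T2 is the identity $K\psi^j=E_j\psi^j$. ∎

**Proof of Corollary 1.2.** We have $\psi(t)=\sum_jc_je^{-iE_jt}\psi^j(\omega t)$. By T3, this series of quasi-periodic functions converges in $\mathcal H^s$ uniformly in $t$, and it satisfies the stated bound. ∎

**Proof of Theorem 1.5.** One has $\mathcal H^s=\{u\in H^{2s}(\mathbb R^m):\langle x\rangle^{\alpha s}u\in L^2\}$, so multiplication by $V$ satisfies A2. It satisfies A3 because the rotation fields $x_i\partial_j-x_j\partial_i$ preserve the assumed estimates. This proves (i).

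For (ii), we conjugate the linear term away. Put $\Lambda=(1+|\xi|^2+|x|^\alpha)^{1/\alpha}$, and let $S^\mu$ be the class of symbols with
$$
|\partial_x^{i}\partial_\xi^{j}v|\le C_{ij}\Lambda^{\mu-|i|-\alpha|j|/2}.
$$
We use the Weyl calculus [H, Ch. 18]. Symbols in $S^\mu$ give bounded operators from $\mathcal H^{s+\mu/\alpha}$ to $\mathcal H^s$. A commutator gains $1+\alpha/2$ orders, and its difference from the quantized Poisson bracket gains three times as many.

Let $\mathcal X$ be the Hamiltonian vector field of $|\xi|^2+Q$. Lemma 5.5, applied twice, gives real vector symbols
$$
b_1\in S^{2-\alpha/2}\subset S^0,\qquad b_2\in S^{3-\alpha}\subset S^{-1},
$$
with $\mathcal Xb_1=x$ and $\mathcal Xb_2=b_1$ outside a compact set. Put
$$
B(\phi)=\operatorname{Op}\big(f\cdot b_1-(\omega\cdot\partial_\phi f)\cdot b_2\big),\qquad K_A=-i\omega\cdot\partial_\phi+A .
$$
Then $i[K_A,B]=f\cdot x+\mathcal R$, where $\mathcal R$ has order $-1$. It follows that
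$$
e^{i\epsilon B}(K_A+\epsilon f\cdot x+\epsilon V)e^{-i\epsilon B}=K_A+\epsilon P,
$$
where
$$
P=e^{i\epsilon B}Ve^{-i\epsilon B}+\frac1\epsilon\int_0^\epsilon e^{isB}\big(is[B,f\cdot x]-\mathcal R\big)e^{-isB}\,ds .
$$

We may assume $\beta<1$. The operator $B$ is self-adjoint and bounded on every $\mathcal H^s$. It is also bounded on $wL^2$, by interpolation, because $[x,B]$ is bounded. In all these norms it depends smoothly on $\phi$, on $\omega$ and on conjugation by rotations. The same is therefore true of $e^{isB}$.

The integral term maps $\mathcal H^{-1/(2\alpha)}$ into $\mathcal H^{1/(2\alpha)}\subset wL^2$, with the same smoothness. Thus $P$ satisfies A2 and A3 uniformly, and it is Lipschitz in $\omega$. We apply Theorem 1.1 and replace $U$ by $e^{-i\epsilon B}U$. ∎

## 5. Technical lemmas

**Lemma 5.1.** *Formula (3.1) holds. Moreover, for large $R$ and $\lambda\in[R/3,3R]$:*

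*(a) If $\lambda\in\operatorname{Spec}H_l$, then $\nu\le CR^\gamma$ and $I(\lambda,\nu)\in\mathbb Z+\frac12+O(R^{-1/2})$.*

*(b) Let $\alpha\ge2$. Then $I_\lambda\asymp R^{\gamma-1}$ in the region $I>0$, and $I$ extends from this region to a $C^2$ function whose second derivatives are $O(R^{-\gamma})$. If $\alpha=2$, then in that region $\nabla I=(\frac14,-\frac12)+O(R^{-\delta/8})$ for $m\geq2$, and $I_\lambda=\frac12+O(R^{-\delta/8})$ for $m=1$.*

*(c) Let $\alpha<2$ and $\nu\le2\rho\sqrt R$. Then $I(\lambda,\nu)=I(\lambda,0)-\nu/2+O(\rho^3R^{-\kappa})$.*

**Proof.** First let $m\ge2$. Writing an eigenfunction as $r^{1-m/2}v(r)Y_l$ gives
$$
(r\partial_r)^2v+p^2v=0,\qquad p^2=r^2(\lambda-Q_0)-\nu^2 .
$$
Put
$$
\hbar=R^{-\gamma},\quad z=R^{-1/\alpha}r,\quad e=\lambda/R,\quad t=\hbar\nu,\quad W(z)=Q_0(r)/R,\quad g=z^2(e-W).
$$
Then $\hbar^2p^2=g-t^2$, and
$$
I=R^\gamma\mathcal I(e,t),\qquad\pi\mathcal I=\int(g-t^2)_+^{1/2}\frac{dz}z .
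$$

By A1, $|W^{(j)}|\le C_jz^{\alpha-j}$. Also $W-z^\alpha=O(R^{-\delta/\alpha})$, both uniformly on bounded sets and in $C^\infty_{\rm loc}(0,\infty)$. Differentiating $\mathcal I(e,0)$ in $e$, with $W$ as integration variable near the turning point, proves (3.1).

These bounds also show that $g$ rises from $0$ to a nondegenerate maximum and then falls through a simple zero. An eigenvalue requires $t^2<\max g$, so $\nu\le CR^\gamma$. Fix a small $t_0>0$.

(a) For $t\ge t_0$, use the variable $\log z$. The problem becomes a semiclassical single well, with potential $-g$ and energy $-t^2$. The Bohr–Sommerfeld rule holds uniformly down to a nondegenerate minimum [HR, CV], and it gives $I\in\mathbb Z+\frac12+O(\hbar)$. Note that $\hbar\le R^{-1/2}$.

Let $t\le t_0$. Denote the inner turning point by $r_-$, and put $r_1=\max(1,2\nu/\sqrt\lambda)$. We claim that at $r=r_1$, up to a constant factor,
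$$
p^{1/2}v=\cos\theta+O(R^{-1/2}),\qquad p^{-1/2}r\partial_rv=-\sin\theta+O(R^{-1/2}), \tag{5.1}
$$
where $\theta=\int_{r_-}^rp\,dr/r-\pi/4$. There are two cases.

- If $\nu\le\sqrt\lambda/2$, then $v=J_\nu(\sqrt\lambda\,r)$ for $r\le1$, and (5.1) is Debye's asymptotic formula.
- Otherwise we rescale $r$ by $\nu/\sqrt\lambda$. The equation then has the small parameter $1/\nu$, uniformly smooth coefficients and one simple turning point. The Airy connection formula gives (5.1) with error $O(1/\nu)$.

Both formulas, with error bounds, are in [O, Ch. 6, 11].

Let $z_0$ be a small constant, with $t_0\ll z_0$. For $r_1\le r\le z_0R^{1/\alpha}$ we have $p\asymp r\sqrt R$ and $(r\partial_r)^jp=O(p)$. The Liouville–Green error on this interval is $O\big(\int dr/(rp)\big)=O(R^{-1/2})$, so (5.1) persists.

The solution decaying at infinity has the analogous form, with phase measured from the outer turning point and error $O(\hbar)$. The Wronskian of the two solutions vanishes, which gives $\cos\pi I=O(R^{-1/2})$.

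(b), (c) The derivative $\partial_e\mathcal I$ is a constant multiple of the rescaled radial period, so it is $\asymp1$. For $t\ge t_0$, the Morse lemma shows that $\mathcal I$ is uniformly smooth up to the boundary $t^2=\max g$.

For $t\le t_0$, use the variable $u=\sqrt g$ near $z=0$. Then
$$
\frac{dz}z=(1+\zeta)\frac{du}u,\qquad|\partial_e^i\partial_u^j\zeta|\le Cu^{\alpha-j}.
$$
Insert a cutoff $\chi(u)$ equal to $1$ for $u\le2t_0$, and substitute $u^2=s^2+t^2$. Up to a uniformly smooth function of $(e,t^2)$,
$$
\pi\mathcal I=\int_0^\infty\frac{s^2}{s^2+t^2}\,\chi\,ds+\int_0^\infty s^2\,\frac{\chi\zeta}{u^2}\,ds .
$$
The first integral is $-\pi t/2$ plus a smooth function of $t^2$.

For the second integral, and for its derivatives in $e$, the first and second $t$-derivatives are $O(t\Omega)$ and $O(\Omega)$ respectively, where $\Omega=\int_0^1(s+t)^{\alpha-2}ds$.

For $\alpha\ge2$ this gives the $C^2$ bound. For $\alpha=2$ we also have $\mathcal I=e/4-t/2+O(R^{-\delta/4})$ in the region $\mathcal I>0$, and interpolation gives the estimate of the gradient.

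For $\alpha<2$ we obtain
$$
\mathcal I(e,t)=\mathcal I(e,0)-t/2+O\big(t^{1+\min(\alpha,1)}|\log t|\big).
$$
Since $t\le2\rho R^{-1/\alpha}$, this is (c).

For $m=1$, (3.1) is proved in the same way, and it implies (b). There are two simple turning points, and the Liouville–Green error between them is $O(R^{-3/2}\log R+\hbar)$. This gives (a), and (c) is trivial. ∎

**Lemma 5.2.** *(a) Uniformly for $\lambda\in[R/2,2R]$,*
$$
\|w\,|H-\lambda|^{-1}1_{|H-\lambda|>d}\,w\|\to0\qquad\text{as }R\to\infty .
$$
*(b) If $m\ge2$, then*
$$
\Big\|w\,1_{H\le3R}\sum_{l>\rho\sqrt R}\pi_l\Big\|\le CR^{D/2}\rho^{-\lfloor\beta/2\rfloor}.
$$

**Proof.** (a) We use the Morawetz multiplier method, in the form of [PV]. Let $\|u\|=1$, with spectral support in $|H-\lambda|\le\eta\le\lambda$, and put
$$
\mathcal M=\sup_{r\ge1}\frac1r\int_{|x|\le r}|u|^2,\qquad Y=\int\langle x\rangle^{\alpha-1}|u|^2 .
$$
For $\varphi=(r^2+|x|^2)^{1/2}$, integration by parts gives
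$$
\operatorname{Re}\langle(H-\lambda)u,\,2\nabla\varphi\cdot\nabla u+u\Delta\varphi\rangle=\int2\nabla\bar u\cdot\varphi''\nabla u-\Big(\tfrac12\Delta^2\varphi+\nabla\varphi\cdot\nabla Q_0\Big)|u|^2 .
$$
Here $\varphi''\ge0$ everywhere, $\varphi''\ge c/r$ on $|x|\le2r$, and $|\Delta^2\varphi|\le C\langle x\rangle^{-3}$. Hence
$$
\frac1r\int_{|x|\le2r}|\nabla u|^2\le C(\eta\sqrt\lambda+\mathcal M+Y).
$$

Let $r_*=(c_*\lambda)^{1/\alpha}$, with $c_*$ small. For $r\le r_*$ we have $Q_0\le\lambda/2$ on $|x|\le2r$, and we pair $(H-\lambda)u$ with $u$ times a cutoff at scale $r$. For $r>r_*$ we use only $\|u\|=1$. The result is
$$
\lambda\mathcal M\le C(\eta\sqrt\lambda+\mathcal M+Y)+\lambda/r_*,
$$
with $C$ independent of $c_*$.

If $\alpha\ge1$, Hölder's inequality gives $Y\le C\lambda^{1-1/\alpha}$. If $\alpha<1$, then $Y\le Cc_*\lambda\mathcal M+r_*^{\alpha-1}$, and the first term is absorbed on the left. In both cases
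$$
\mathcal M\le C(\eta R^{-1/2}+R^{-1/\alpha}).
$$

A dyadic decomposition in $x$ gives $\|wu\|^2\le C\mathcal M^{\min(\beta,1)}$, since $\beta\ne1$. The norm in (a) is therefore at most
$$
\frac CR+C\sum_{\eta}\eta^{-1}\big(\eta R^{-1/2}+R^{-1/\alpha}\big)^{\min(\beta,1)},
$$
where $\eta$ runs dyadically from $d$ to $\lambda$. With our choice of $d$, this is $O(\rho^{-1}+R^{-1/2}\log R)$.

(b) Let $u$ be a normalized eigenfunction of $-\partial_r^2+(\nu^2-\frac14)r^{-2}+Q_0$ with eigenvalue at most $3R$. Pairing its equation with $r^{-2j}u$ gives
$$
(\nu^2-\tfrac14-j^2)\|r^{-j-1}u\|^2\le3R\|r^{-j}u\|^2 .
$$
So for fixed $j$ and $l>\rho\sqrt R$ we have $\|r^{-j}u\|\le(4/\rho)^j$. Take $j=\lfloor\beta/2\rfloor$ and sum the squares over the $O(R^D)$ eigenfunctions. ∎

**Lemma 5.3.** *If $\tilde P$ has the smoothness required in A3, then its Fourier coefficients satisfy*
$$
\|\pi_l\tilde P_k\pi_{l'}\|\le C_N(1+|k|+|l-l'|)^{-N}\qquad\text{for all }N.
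$$

**Proof.** The decay in $k$ is clear, so let $m\geq2$ and $l\ge l'$. For unit vectors $u=\pi_lu$ and $v=\pi_{l'}v$, the function $g\mapsto\langle u,T_g\tilde P_kT_g^{-1}v\rangle$ is $O(\langle k\rangle^{-\infty})$ in every $C^N(SO(m))$.

Let $\mathcal Y_l$ denote the spherical harmonics of degree $l$. This function involves only the irreducible representations $\sigma$ occurring in $\mathcal Y_l\otimes\mathcal Y_{l'}$. For such $\sigma$, the representations $\mathcal Y_l$ and $\sigma\otimes\mathcal Y_{l'}$ have a common component. So the generator of a plane rotation has in $\sigma$ an eigenvalue of modulus at least $l-l'$, and the Casimir eigenvalue of $\sigma$ is at least $(l-l')^2$.

Sobolev's inequality on $SO(m)$ now gives the required bound at $g=1$. ∎

**Lemma 5.4.** *If $C_1=C_1(\alpha,n)$ is large enough, then $|\Pi\setminus\mathcal D_\Gamma|\to0$ as $\Gamma\to\infty$.*

**Proof.** By the Remez inequality, $|\{\omega\in\Pi:|p(\omega)-t|<\eta\}|\le C\eta^c$, uniformly over forms $p$ and real $t$. Summing over the forms and over the $O(\mathsf h)$ relevant values of $t$ deals with (3.3).

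For (3.2) we use the polynomial case of [KM, Thm. 5.2], which reads as follows. Let $G:\mathbb R^n\to GL_N(\mathbb R)$ be polynomial of bounded degree. Suppose that $\sup_\Pi\|G(\omega)v\|\ge\varrho>0$ for all nonzero $v\in\bigwedge^j\mathbb Z^N$, $1\le j\le N$. Then the set of $\omega\in\Pi$ for which $G(\omega)\mathbb Z^N$ has a nonzero vector of norm at most $\eta$ has measure at most $C\eta^c$. The constants $C,c>0$ depend only on $n$, $N$, $\varrho$ and the degree.

Fix $p=(p_1,\dots,p_s)$, an integer $B\ge1$ and $0<\xi<1$. Put
$$
G(\omega)(b_0,b)=\xi^{1/(s+1)}\big(\xi^{-1}B^{s-1}(Bb_0+b\cdot p(\omega)),\ b/B\big).
$$
Write a $j$-vector as $v=e_0\wedge v'+v''$, where $v'$ and $v''$ do not contain $e_0$. The part of $G(\omega)v$ containing $e_0$ is
$$
\xi^{j/(s+1)-1}B^{s-j}\,e_0\wedge(Bv'+\iota_{p(\omega)}v'').
$$
The last bracket is a nonzero polynomial with integer coefficients, because $1,p_1,\dots,p_s$ are linearly independent. For $j=s+1$ it equals $Bv'$. So the hypothesis holds with $\varrho$ independent of $p$, $B$ and $\xi$.

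Consequently, the set where $|b\cdot p(\omega)|\le\xi B^{1-s}$ for some $0<|b|\le B$ has measure at most $C\xi^{c/4}$. Take $B=2^i$ and $\xi=C\Gamma^{-1}(\mathsf h(i+1))^{-C_1}$. There are polynomially many tuples of height $\mathsf h$, so for large $C_1$ the sum over $i$ and over the tuples is $O(\Gamma^{-c/4})$. ∎

**Lemma 5.5.** *Let $Q$ be as in Theorem 1.5(ii). Let $v\in S^\mu$ be $\mathbb R^m$-valued and equivariant, that is, $v(gx,g\xi)=gv(x,\xi)$ for $g\in O(m)$. Then there is a real equivariant $b\in S^{\mu+1-\alpha/2}$ with $\mathcal Xb=v$ outside a compact set.*

**Proof.** Rescale a region of high energy to energies near $1$. Then $Q$ becomes $|x|^\alpha$ plus lower order terms with small coefficients, and the unit of time is of order $\Lambda^{1-\alpha/2}$. Let $\Phi^t$ be the flow.

On an orbit of energy $e$ and angular momentum $J=|x\wedge\xi|$, the function $u=|x|^2$ satisfies
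$$
\dot u^2=16\big(u(e-Q)-J^2\big).
$$
This is motion in a polynomial well with a nondegenerate minimum. Away from that minimum the turning points are simple, also when $J=0$. So the period $T$ is a smooth positive function on phase space.

The map $\Phi^T$ rotates each orbit in its plane by an angle $\theta$. By equivariance, $v$ lies in that plane, and so
$$
v\circ\Phi^T+v\circ\Phi^{-T}=2\cos\theta\;v .
$$
Applying this to $x$ and to $\xi$, which do not vanish together, shows that $\cos\theta$ is smooth.

We check that $\cos\theta<1$ for $Q=|x|^\alpha$.

- If $J=0$, then $\theta=\pi$.
- On circular orbits, $\theta=2\pi/\sqrt{\alpha+2}$.
- Otherwise $y=1/|x|$, as a function of the polar angle, solves $y''+y=\frac{\alpha}{2J^2}y^{-\alpha-1}$. Differentiating and applying Sturm comparison, we find that consecutive zeros of $y'$ are less than $\pi$ apart. So $0<\theta<2\pi$.

By compactness, $1-\cos\theta\ge c>0$, and this persists for small lower order terms. At high energy we may therefore put
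$$
b=\frac1{2\cos\theta-2}\int_0^T(v\circ\Phi^t-v\circ\Phi^{-t})\,dt .
$$
Since $T$ and $\theta$ are constants of motion, $\mathcal Xb=v$. The symbol estimates follow by undoing the rescaling, and a cutoff in energy extends $b$ to the whole phase space. ∎
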